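\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Per}{\mathcal{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Comp}{Comp}

\begin{document}

\title[A kneading criterion for H\"older welding]{A kneading criterion for H\"older conformal welding of unicritical laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
L.~Huang introduced a combinatorial Collet--Eckmann condition for unicritical laminations. He proved, in degree two, that it yields a H\"older conformal welding and that almost every angle satisfies it. We prove that in every degree this condition is both necessary and sufficient for H\"older welding, and that it is equivalent to an explicit condition on the kneading sequence. The same condition characterizes the kneading sequences of Collet--Eckmann $S$-unimodal maps. The exceptional angles form a set of Hausdorff dimension zero, and we show that this is optimal by determining the Hausdorff measures of the set. In particular, it has positive logarithmic capacity in every arc.
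\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation \& Background}
We study which unicritical laminations of the circle can be welded into a H\"older tree, that is, a dendrite whose complement is a H\"older domain. Let $p_c(z)=z^d+c$, with Julia set $J_c$. The parameter $c$ is \textit{Collet--Eckmann (CE)} if $c\in J_c$ and $|(p_c^n)'(c)|\geq C\lambda^n$ for some $C>0$, $\lambda>1$ and all $n$. By work of J.~Graczyk and S.~Smirnov \cite{GSm} and F.~Przytycki \cite{P}, these are exactly the parameters for which $J_c$ is a H\"older tree. The CE condition also has a topological form, which concerns the pull-backs of small disks along all orbits \cite{NP,PR,PRS}.

The condition is typical. J.~Graczyk and G.~\'Swi\k{a}tek \cite{GSw} and S.~Smirnov \cite{Sm} proved that almost every parameter ray lands at a CE parameter. Smirnov showed more: the exceptional angles have \textit{strongly recurrent} kneading sequences, and so form a set of Hausdorff dimension zero.

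P.~Lin and S.~Rohde \cite{LR} gave a general sufficient condition for a lamination to admit a H\"older conformal welding, and Lin \cite{Lin} studied the laminations of semihyperbolic quadratic polynomials. Building on this, L.~Huang \cite{H} defined the \textit{combinatorial Collet--Eckmann (CCE) condition} for the unicritical lamination $\approx_\alpha$ of an angle $\alpha$. For $d=2$ he proved that CCE implies the existence of a H\"older welding, and that CCE holds for Lebesgue almost every $\alpha$. He left open the case $d\geq3$, and the question whether CCE holds outside a set of dimension zero.

The conditions of Smirnov and Huang were only shown to be sufficient. For interval maps, D.~Sands \cite{Sa} found conditions on the kneading sequence which imply CE and others which exclude it; see \cite{AC,OV} for recent work. For instance, the first disagreement times $R(j)$ defined below have bounded averages if the map is CE \cite{OV}. We know of no earlier explicit condition on the kneading sequence which is both necessary and sufficient.

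\subsection{Statement of Results}
Fix $d\geq2$. We identify $\T=\mathbb R/\mathbb Z$ with the unit circle and put $h(x)=dx$ and $\A=\{0,\dots,d-1\}$. For $\alpha\in[0,1)$ and $e\in\A$, let $T_e$ be the open arc from $(\alpha+e)/d$ to $(\alpha+e+1)/d$. An \textit{itinerary} of $x\in\T$ is a sequence $w_1w_2\ldots\in\A^\infty$ with $h^{k-1}(x)\in\overline{T_{w_k}}$ for all $k$. The lamination $\approx_\alpha$ is the smallest equivalence relation which identifies points with a common itinerary.

If $\alpha$ is not periodic under $h$, it has a single itinerary, the \textit{kneading sequence} $\nu(\alpha)$. We say that $\alpha$ has \textit{aperiodic kneading} if, in addition, $\nu(\alpha)$ is not periodic under the shift. Strictly preperiodic sequences are allowed. We write $\Per$ for the set of all other angles. Their parameter rays never land at CE parameters (Theorems~\ref{kiwi} and~\ref{ce}), so we set them aside.

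Let $\nu=\nu_1\nu_2\ldots\in\A^\infty$. For $j\geq1$ put
\[
R(j)=\inf\{m\geq1:\nu_{j+m}\neq\nu_m\}.
\]
If $\nu$ is not periodic, these numbers are finite. We then form a directed graph on the positive integers with two edges leaving each $j$, one to $R(j)$ and one to $j+R(j)$, both of length $R(j)$. For an integer $K\geq1$, the \textit{escape time} $E_K(j)\in[0,\infty]$ is the length of a shortest directed path from $j$ to the set $\{i:R(i)\leq K\}$. Thus
\[
E_K(j)=\begin{cases}0,&R(j)\leq K,\\
R(j)+\min\{E_K(R(j)),\,E_K(j+R(j))\},&R(j)>K.\end{cases}
\]

\begin{definition}
A non-periodic sequence $\nu$ satisfies the \textit{kneading Collet--Eckmann (KCE) condition} if, for some $K$,
\[
\sup_{n\geq1}\ \frac1n\sum_{j=1}^nE_K(j)<\infty .
\]
\end{definition}

The definition of CCE is recalled in Section~\ref{cce_sec}. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\alpha$ have aperiodic kneading. The following are equivalent.
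\begin{enumerate}
\item[(a)] The angle $\alpha$ satisfies the CCE condition for degree $d$.
\item[(b)] The lamination $\approx_\alpha$ admits a H\"older continuous conformal welding.
\item[(c)] The parameter ray of angle $\alpha$ lands at a CE parameter $c$.
\item[(d)] The sequence $\nu(\alpha)$ satisfies the KCE condition.
\item[(e)] For some $K$ and $M$, the positive integers which lie in at most $M$ of the intervals $[j,j+E_K(j))$, $j\geq1$, have positive lower density.
\end{enumerate}
In this case the welding is unique. It is the Riemann map onto the complement of the H\"older tree $J_c$, and it sends $\alpha$ to $c$.
\end{theorem}

The criterion also applies on the interval. By an \textit{$S$-unimodal map} we mean a $C^3$ self-map of a compact interval which maps the boundary into itself, has a single critical point, interior and nondegenerate, and has negative Schwarzian derivative. Its kneading sequence records on which side of the critical point the iterates of the critical value lie.

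\begin{corollary}\label{real}
An $S$-unimodal map with only repelling cycles satisfies the Collet--Eckmann condition if and only if its kneading sequence satisfies KCE.
\end{corollary}

Next we determine the size of the set $\Bad$ of angles with aperiodic kneading for which (a)--(e) fail. A \textit{gauge} is a continuous nondecreasing function $\omega:(0,1]\to(0,\infty)$ such that $\omega(0+)=0$ and $\omega(r)/r$ is nonincreasing. We write $\mathcal H^\omega$ for the corresponding Hausdorff measure.

\begin{theorem}\label{size}
For every $d\geq2$, the set $\Bad\cup\Per$ has Hausdorff dimension zero. Moreover, for every gauge $\omega$ and every nondegenerate arc $I\subseteq\T$,
\[
\mathcal H^\omega(\Bad\cap I)=\begin{cases}0,&\text{if }\liminf_{r\to0}\log\omega(r)/\log r>0,\\
\infty,&\text{otherwise}.\end{cases}
\]
The set $\Bad\cap I$ has positive logarithmic capacity.
\end{theorem}

So CCE holds outside a set of dimension zero in every degree, and no smaller bound holds in terms of Hausdorff measures or logarithmic capacity. For condition (c), the dimension statement is Smirnov's theorem \cite{Sm}, and we derive it quickly from (e). What is new in Theorem~\ref{size} is the statement for CCE and the matching lower bound.

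Section~\ref{pre_sec} contains the preliminaries and an outline of the proofs. We study escape times in Section~\ref{esc_sec} and the CCE condition in Section~\ref{cce_sec}. Theorem~\ref{main} and Corollary~\ref{real} are proved in Section~\ref{main_sec}, and Theorem~\ref{size} in Section~\ref{size_sec}. In Section~\ref{ex_sec} we show that KCE holds for some strongly recurrent angles, which the typicality arguments of \cite{Sm,H} exclude, and that $E_K$ cannot be replaced by $R$. We also show that the conjecture proposed in \cite{H} as a route to dimension zero is false.

\section{Preliminaries}\label{pre_sec}
The length of a finite word $u$ is $|u|$, and $\sigma$ is the shift on $\A^\infty$. Arcs $[x,y]\subseteq\T$ run counterclockwise, and $|I|$ is the length of an arc $I$. We write $B(z,r)$ for an open ball, and $\Comp_zU$ for the component of $U$ containing $z$.

\subsection{Laminations and Julia Sets}
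A \textit{conformal welding} of $\approx_\alpha$ is a conformal map $\varphi(z)=z+O(1/z)$ of $\{|z|>1\}$ which extends continuously to $\T$ and satisfies $\varphi(x)=\varphi(y)\Leftrightarrow x\approx_\alpha y$ there. If $J_c$ is connected, $\varphi_c$ denotes the Riemann map onto the basin of infinity with this normalization. It satisfies
\[
\varphi_c(z^d)=p_c(\varphi_c(z)),\qquad \varphi_c(e^{2\pi i/d}z)=e^{2\pi i/d}\varphi_c(z).
\]
The \textit{impression} of $x\in\T$ is the cluster set of $\varphi_c$ at $x$. The \textit{parameter ray} of angle $\alpha$ consists of the parameters for which the critical value escapes with external angle $\alpha$. Its \textit{limit points} are its accumulation points in the connectedness locus.

We use three known theorems. The first is due to J.~Kiwi. We state it for the critical portrait $\{h^{-1}(\alpha)\}$, whose impression contains all limit points of the parameter ray.

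\begin{theorem}[{\cite[Theorem~1]{K2}, \cite{K1}}]\label{kiwi}
Let $c$ be a limit point of the parameter ray of angle $\alpha$. If $\alpha\in\Per$, then $p_c$ has a non-repelling cycle in $\C$. Otherwise all cycles of $p_c$ in $\C$ are repelling, and $\approx_\alpha$ is the smallest equivalence relation which identifies angles whose impressions meet. In the latter case the classes of $\approx_\alpha$ are finite and pairwise unlinked.
\end{theorem}

\begin{theorem}[\cite{GSm,P,PR,PRS}]\label{ce}
If $c\in J_c$, the following are equivalent, and they imply that all cycles of $p=p_c$ in $\C$ are repelling.
\begin{enumerate}
\item The parameter $c$ is CE.
\item The map $\varphi_c$ extends H\"older continuously to $\T$.
\item There are $r,C>0$ and $\theta\in(0,1)$ such that for all $z\in J_c$ and $n\geq0$, the components of $p^{-n}(B(z,r))$ have diameter at most $C\theta^n$.
\item There are $r,M,P>0$ such that for every $z\in J_c$ there are positive integers $n_1<n_2<\cdots$ with $n_j\leq Pj$ and
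\[
\#\{1\leq i\leq n_j:c\in\Comp_{p^i(z)}p^{-(n_j-i)}(B(p^{n_j}(z),r))\}\leq M.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{JS}]\label{js}
Let $J\subseteq\C$ be the boundary of a simply connected H\"older domain in the sphere. Then $J$ has zero area and is removable for continuous $W^{1,2}$ functions. In particular, a continuous function on $\C$ which is holomorphic off $J$, and whose derivative is square integrable on bounded subsets of $\C\setminus J$, is entire.
\end{theorem}

\subsection{Symbolic Dynamics and the Model Dendrite}
The following model goes back to C.~Penrose \cite{Pe} and to C.~Bandt and K.~Keller \cite{BK}. Let $\nu\in\A^\infty$ be non-periodic. For every finite word $u$, possibly empty, identify the $d$ sequences $ue\nu$, $e\in\A$. As $\nu$ is not periodic, a sequence has at most one decomposition $ue\nu$, and $\sigma^j\nu$ has none. So we obtain an equivalence relation. It is closed, since $ue\nu$ and $ue'\nu$ are close when $u$ is long. The quotient $X$ is therefore compact and metrizable, and we fix a metric on it.

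The shift induces a continuous map $f:X\to X$. Prefixing a word $u$ induces a continuous map $g_u:X\to X$ with $f^{|u|}\circ g_u=\mathrm{id}$. Its image $X_u$ is a \textit{cylinder of depth} $|u|$. The diameters of the cylinders tend to zero uniformly with the depth, and $f$ is at most $d$-to-one. We put
\[
o=[e\nu],\qquad v=f(o)=[\nu],\qquad v_j=f^j(v).
\]
The only representative of $v_j$ is $\sigma^j\nu$. Hence $o$ is not periodic, and $v_j\neq v$ for $j\geq1$. We have $X_e\cap X_{e'}=\{o\}$ for distinct letters $e,e'$. Consequently,
\begin{equation}\label{side}
\text{a connected set which avoids $o$ lies in a single $X_e$.}
\end{equation}

\begin{lemma}\label{dendrite}
The space $X$ is a dendrite.
\end{lemma}

\begin{proof}
Any two cylinders of depth $n$ are joined by a chain of cylinders of depth $n$ in which consecutive ones meet. This follows by induction, applying the maps $g_e$ and using that every $X_e$ contains $o$. So $X$ is connected. It is then a finite union of arbitrarily small continua $X_u$, hence locally connected. If $S$ were a simple closed curve, then \eqref{side} applied to $S\setminus\{o\}$ would give $S\subseteq X_e$ for some $e$, and $f(S)$ would again be a simple closed curve. By induction $S$ would lie in cylinders of every depth, which is impossible.
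\end{proof}

For $x,y\in X$ we write $[x,y]$ for the arc joining them. As in any dendrite, this arc lies in every connected set containing $x$ and $y$, and its diameter tends to zero uniformly with $\dist(x,y)$.

\begin{lemma}\label{proj}
Let $\alpha$ have aperiodic kneading and let $\nu=\nu(\alpha)$. Sending a point to the class of any of its itineraries defines a continuous surjection $\pi:\T\to X$ whose fibers are the classes of $\approx_\alpha$. It satisfies $\pi\circ h=f\circ\pi$, $\pi(\alpha)=v$ and $\pi(\overline{T_e})\subseteq X_e$.
\end{lemma}

\begin{proof}
An orbit meets $h^{-1}(\alpha)$ at most once, and follows the orbit of $\alpha$ afterwards. So $\pi$ is well defined and constant on the classes. The set of pairs consisting of a point and one of its itineraries is compact, so $\pi$ is continuous. Since $h(\overline{T_e})=\T$, every sequence is an itinerary. For the same reason, given $u$ and $e$, some preimage of $(\alpha+e)/d$ under $h^{|u|}$ has both itineraries $u(e-1)\nu$ and $ue\nu$, with letters read modulo $d$. Thus each fiber is a single class. The last assertions are immediate.
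\end{proof}

In particular $\approx_\alpha$ is the equivalence relation generated by the itinerary relation of \cite[Section~2.2]{H}.

\subsection{Structure of Proofs}
All the conditions will be compared with one property of the model. For $x\in X$ and $\rho>0$, put
\[
N_\rho(x,n)=\#\{1\leq i\leq n:\diam f^{n-i}([v,f^i(x)])<\rho\}.
\]

\begin{definition}
The sequence $\nu$ has \textit{finite criticality (FC)} if there are $\rho,M,P>0$ such that for every $x\in X$ there are positive integers $n_1<n_2<\cdots$ with $n_j\leq Pj$ and $N_\rho(x,n_j)\leq M$.
\end{definition}

The name is borrowed from \cite{NP}. Since $X$ is compact, FC does not depend on the metric. We shall prove
\[
\text{(d)}\Rightarrow\text{(e)}\Rightarrow\text{FC}\Rightarrow\text{(c)}\Rightarrow\text{(b)}\Rightarrow\text{(d)},
\qquad \text{(b) and FC}\Rightarrow\text{(a)}\Rightarrow\text{FC}.
\]
The main point is that $E_K(j)$ measures the time which the arc $[v,v_j]$ needs to become large. The welding is obtained from Theorem~\ref{kiwi}, so the criterion of \cite{LR} is not needed.

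\section{Escape Times}\label{esc_sec}
In this section $\nu$ is any non-periodic sequence, and $\Gamma_j=[v,v_j]$ for $j\geq1$.

\subsection{Splitting of Arcs}
The graph which defines $E_K$ comes from the following rule. It is familiar from the Hofbauer tower and from Thurston's algorithm for core entropy \cite{T}.

\begin{lemma}\label{split}
Let $R=R(j)$, $u=\nu_1\ldots\nu_R$ and $u'=\nu_{j+1}\ldots\nu_{j+R}$. Then
\[
\Gamma_j=g_u(\Gamma_R)\cup g_{u'}(\Gamma_{j+R}),\qquad f^R(\Gamma_j)=\Gamma_R\cup\Gamma_{j+R}.
\]
\end{lemma}

\begin{proof}
The words $u$ and $u'$ differ only in the last letter, so $X_u\cap X_{u'}$ is the single point $g_u(v)=g_{u'}(v)$. The arcs $g_u(\Gamma_R)$ and $g_{u'}(\Gamma_{j+R})$ join this point to $g_u(v_R)=v$ and to $g_{u'}(v_{j+R})=v_j$, respectively.
\end{proof}

\begin{lemma}\label{escape}
For every $K$ there is $r_K>0$ such that the following hold for all $j$.
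\begin{enumerate}
\item If $E_K(j)<\infty$, then $\diam f^{E_K(j)}(\Gamma_j)\geq r_K$.
\item If $0\leq m<E_K(j)-K$, then $\Gamma_j$ is a union of at most $2^{1+m/K}$ arcs, each contained in a cylinder of depth $m+K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r_K>0$ be the distance from $v$ to the union of the cylinders of depth $K$ other than $X_{\nu_1\ldots\nu_K}$. If $R(i)\leq K$, then $v_i$ lies in this union, so $\diam\Gamma_i\geq r_K$. By Lemma~\ref{split}, applied along a shortest path, $f^{E_K(j)}(\Gamma_j)$ contains such an arc $\Gamma_i$.

(2) We use induction on $m$, for all $j$ at once. Note that each $\Gamma_i$ lies in a cylinder of depth $R(i)-1$, because its endpoints do. Since $E_K(j)>0$, we have $R:=R(j)>K$. If $m+K<R$, one arc suffices. Otherwise both indices $i\in\{R,j+R\}$ satisfy
\[
E_K(i)\geq E_K(j)-R>m+K-R\geq0,
\]
and so $R(i)>K$. If $m\leq R$, the two arcs of Lemma~\ref{split} lie in cylinders of depth $R+K\geq m+K$. If $m>R$, we apply the induction hypothesis with $m-R$ to both arcs $\Gamma_i$, and take images under $g_u$ and $g_{u'}$. This gives at most $2\cdot2^{1+(m-R)/K}\leq2^{1+m/K}$ arcs.
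\end{proof}

For large $K$, the number of pieces in (2) grows too slowly to offset exponential shrinking. This is why KCE is necessary.

\begin{proposition}\label{nec}
Let $c$ be a CE parameter. Let $Z\subseteq X$ be a continuum with $v\in Z$ and $f(Z)\subseteq Z$, and let $\psi:Z\to J_c$ be continuous with $\psi\circ f=p_c\circ\psi$ and $\psi(v)=c$. Then $\nu$ satisfies KCE.
\end{proposition}

\begin{proof}
Write $p=p_c$. We have $0<|p^j(0)|\leq2$ for $j\geq1$, and the products $\prod_{j=1}^nd|p^j(0)|^{d-1}=|(p^n)'(c)|$ are bounded away from zero. Hence for some $Q$ and all $n$,
\begin{equation}\label{sum}
\sum_{j=1}^n\log\frac2{|p^j(0)|}\leq Qn,
\end{equation}
and all terms of this sum are nonnegative.

Take $r,C,\theta$ from Theorem~\ref{ce}(3). Choose $K$ so large that $\kappa:=2^{1/K}\theta<1$ and $\diam\psi(Z\cap X_u)<r$ whenever $|u|=K$. Note that $\Gamma_j\subseteq Z$. Let $0\leq m<E_K(j)-K$, and let $\gamma$ be one of the arcs of Lemma~\ref{escape}(2). The set $p^m(\psi(\gamma))=\psi(f^m(\gamma))$ has diameter less than $r$, so $\diam\psi(\gamma)\leq C\theta^m$. Adding over the arcs, we get
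\[
|p^j(0)|^d=|p^j(c)-c|\leq\diam\psi(\Gamma_j)\leq2C\kappa^m.
\]
Thus $E_K(j)\leq C'(1+\log(2/|p^j(0)|))$ with $C'$ independent of $j$, and \eqref{sum} gives KCE.
\end{proof}

\subsection{Large Continua Stay Large}
For polynomials the next property is known as backward stability \cite{Le,BO}. In the model it has a short proof.

\begin{lemma}\label{stable}
For every $r>0$ there is $\rho>0$ such that every continuum $Y\subseteq X$ with $\diam Y\geq r$ satisfies $\diam f^m(Y)\geq\rho$ for all $m\geq0$.
\end{lemma}

\begin{proof}
The continua of diameter at least $r$ form a compact family in the Hausdorff metric, and no iterate of $f$ collapses one of them to a point. So the assertion holds for any bounded range of $m$.

By \eqref{side}, if $Y,\dots,f^{k-1}(Y)$ all avoid $o$, then $Y$ lies in a cylinder of depth $k$. Hence $v\in f^a(Y)$ for some $a\geq1$ bounded in terms of $r$. The diameter of $f^a(Y)$ is bounded below in terms of $r$. Repeating the argument, we find $q\geq1$, bounded in terms of $r$, with $v\in f^{a+q}(Y)$. This continuum also contains $v_q$, so it contains $\Gamma_q$. It therefore suffices to show, for each fixed $q$, that the continua $Y_m=f^m(\Gamma_q)$ have diameters bounded away from zero.

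Suppose not. No $Y_m$ is a point, so $Y_m\to\{z\}$ for some $z$ along a sequence $m\to\infty$. Since $Y_m$ contains $v_m$ and $f^q(v_m)$, we have $f^q(z)=z$. The orbit of $z$ then avoids $o$, so $z$ has a single representative $uuu\ldots$ with $|u|=q$. The cylinders $X_{u^k}$ are neighborhoods of $z$ which shrink to $z$. Fix $l\geq1$ such that $X_{u^l}$ is disjoint from every $X_w$ with $|w|=q$ and $w\neq u$.

Assume that $Y_m\subseteq X_{u^k}$ with $k\geq l$ and $m\geq q$. Then $Y_{m-q}\subseteq\bigcup_{|w|=q}X_{wu^k}$. The cylinder with $w=u$ lies in $X_{u^l}$, and the others are disjoint from $X_{u^l}$. The set $Y_{m-q}$ is connected and contains $v_m\in Y_m\subseteq X_{u^l}$. Hence $Y_{m-q}\subseteq X_{u^{k+1}}$.

Now $Y_m\subseteq X_{u^l}$ for arbitrarily large $m$. Iterating the previous step, we see that one of $Y_0,\dots,Y_{q-1}$ lies in $X_{u^k}$ for all $k$. It is then a point, a contradiction.
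\end{proof}

\subsection{From the Critical Orbit to All Orbits}
Conditions (d) and (e) of Theorem~\ref{main} make sense for every non-periodic $\nu$. The double counting in the next proof is adapted from Smirnov's argument in \cite{Sm}; see also \cite[Section~4.3]{H}.

\begin{proposition}\label{transfer}
Condition \textup{(d)} implies \textup{(e)}, and \textup{(e)} implies FC.
\end{proposition}

\begin{proof}
Put $b(m)=\#\{j\geq1:j\leq m<j+E_K(j)\}$. Then $\sum_{m\leq n}b(m)\leq\sum_{j\leq n}E_K(j)$, so (d) implies (e) by Markov's inequality.

Assume (e). Since $b(0)=0$, there is $\delta>0$ with
\begin{equation}\label{dens}
\#\{0\leq m<n:b(m)\leq M\}\geq\delta n\qquad\text{for all }n\geq1.
\end{equation}
Fix $x\in X$ and $L\geq1$, and write $x_i=f^i(x)$. For $1\leq i\leq L$ let
\[
I_i=\{n:i\leq n\leq L,\ \diam f^m([v,x_i])<r_K/2\text{ for all }0\leq m\leq n-i\}.
\]
This set is empty or is an interval of integers starting at $i$.

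Suppose that $n\in I_i\cap I_{i+j}$ with $j\geq1$. The continua $[v,x_{i+j}]$ and $f^j([v,x_i])$ share the point $x_{i+j}$, and their union contains $v$ and $v_j$. So the union contains $\Gamma_j$. It follows that $\diam f^m(\Gamma_j)<r_K$ for $0\leq m\leq n-i-j$. By Lemma~\ref{escape}(1), $j\leq n-i<j+E_K(j)$. We have shown that
\[
\#\{i'>i:n\in I_{i'}\}\leq b(n-i)\qquad\text{for }n\in I_i.
\]

Now count the pairs $(i,n)$ with $n\in I_i$ and $b(n-i)\leq M$. For a given $n$, the index $i$ must be one of the $M+1$ largest indices with $n\in I_i$. For a given $i$, there are at least $\delta\,\#I_i$ pairs by \eqref{dens}. Therefore
\[
\sum_{i=1}^L\#I_i\leq QL,\qquad Q=(M+1)/\delta .
\]
Take $\rho$ from Lemma~\ref{stable} for $r=r_K/2$. If $i\leq n\leq L$ and $\diam f^{n-i}([v,x_i])<\rho$, then $n\in I_i$. So $\sum_{n=1}^LN_\rho(x,n)\leq QL$. Taking $L=2j$, we find at least $j$ integers $n\in[1,2j]$ with $N_\rho(x,n)\leq2Q$. This is FC with $P=2$.
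\end{proof}

\section{The Combinatorial Collet--Eckmann Condition}\label{cce_sec}
In this section $\alpha$ has aperiodic kneading and $\nu=\nu(\alpha)$.

\subsection{Gluing Links and Gluing Circuits}
We recall the definitions from \cite[Sections~2 and~3]{H}; the circuits originate in \cite{LR}. A \textit{gluing link} is a union $D$ of finitely many disjoint closed arcs $[a_i,b_i]$, indexed cyclically in counterclockwise order, with $b_i\approx_\alpha a_{i+1}$. Its image $\pi(D)$ is connected.

Given gluing links $D(x)\ni x$ for $x\in\T$, their pull-backs are defined by $D^{(0)}(x)=D(x)$ and, with $D'=D^{(m-1)}(h(x))$,
\begin{equation}\label{pull}
D^{(m)}(x)=\begin{cases}h^{-1}(D'),&\text{if }\alpha\in D',\\
h^{-1}(D')\cap T_e,&\text{if }\alpha\notin D'\text{ and }x\in T_e.\end{cases}
\end{equation}
The \textit{encounter number} is $N(x,n)=\#\{1\leq i\leq n:\alpha\in D^{(n-i)}(h^i(x))\}$.

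\begin{definition}
An \textit{$(N,C,r)$-nice gluing circuit} consists of disjoint closed arcs $A_1',A_1,\dots,A_n',A_n$ in counterclockwise order, where $1\leq n\leq N$ and indices are cyclic, with the following properties.
\begin{enumerate}
\item The diameters of $A_j$, $A_j'$ and $A_j\cup A_j'$ lie in $[r/C,Cr]$.
\item The arc $A_j$ carries a probability measure $\mu_j$ with
\[
\iint\log\frac{\diam A_j}{|x-y|}\,d\mu_j(x)\,d\mu_j(y)\leq C,
\]
and $A'_j$ carries a probability measure $\mu_j'$ with the analogous bound.
\item There is a measure preserving bijection $\phi_j$ between subsets of full measure of $(A_j,\mu_j)$ and $(A_{j+1}',\mu_{j+1}')$ such that $y\approx_\alpha\phi_j(y)$.
\end{enumerate}
Let $H_j$ be the closed arc from the beginning of $A_j'$ to the end of $A_j$. The circuit is \textit{around} $x$ if $x\in H_j\setminus(A_j\cup A_j')$ for some $j$. It is \textit{contained in} $D$ if every $H_j$ lies in $D$.
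\end{definition}

The order of the arcs follows the figures of \cite{H}. The arc between $A_j'$ and $A_j$ counts as part of the circuit, as it does in the pull-back argument of \cite[Section~3.3]{H}.

\begin{definition}[\cite{H}]\label{ccedef}
The angle $\alpha$ satisfies \textit{CCE} if there are gluing links $D(x)\ni x$ and constants $N,C,r,M,P$ such that for every $x\in\T$:
\begin{enumerate}
\item $D(x)$ contains an $(N,C,r)$-nice gluing circuit around $x$;
\item there are positive integers $n_1<n_2<\cdots$ with $n_j\leq Pj$ and $N(x,n_j)\leq M$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{compare}
Let $D(y)\ni y$, $y\in\T$, be gluing links, and let $\rho>0$.
\begin{enumerate}
\item If $\diam\pi(D(y))<\rho$ for all $y$, then $N(x,n)\leq N_\rho(\pi(x),n)$.
\item If $\pi^{-1}(B(\pi(y),\rho))\subseteq D(y)$ for all $y$, then $N_\rho(\pi(x),n)\leq N(x,n)$.
\end{enumerate}
\end{lemma}

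\begin{proof}
(1) For every $D'\subseteq\T$ we have $\pi(h^{-1}(D')\cap\overline{T_e})=g_e(\pi(D'))$. If $\alpha\in D'$, all these sets contain $o$. By \eqref{pull} and induction, $\pi(D^{(m)}(y))$ is connected, and $f^m$ maps it into $\pi(D(h^m(y)))$. So if $\alpha\in D^{(n-i)}(h^i(x))$, then $f^{n-i}$ maps the arc $[v,f^i(\pi(x))]$ into $\pi(D(h^n(x)))$.

(2) We claim that if $Y\ni\pi(y)$ is connected and $\diam f^m(Y)<\rho$, then $\pi^{-1}(Y)\subseteq D^{(m)}(y)$. For $m=0$ this follows from the hypothesis. For $m\geq1$, induction gives $\pi^{-1}(f(Y))\subseteq D':=D^{(m-1)}(h(y))$, and so $\pi^{-1}(Y)\subseteq h^{-1}(D')$. This settles the case $\alpha\in D'$. If $\alpha\notin D'$, then $v\notin f(Y)$. By \eqref{side}, $Y\subseteq X_e\setminus\{o\}$ for some $e$. Then $y\in\pi^{-1}(Y)\subseteq T_e$, and the claim follows. Now apply it with $y=h^i(x)$, $Y=[v,\pi(y)]$ and $m=n-i$.
\end{proof}

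\subsection{CCE Implies Finite Criticality}

\begin{proposition}\label{ccefc}
If $\alpha$ satisfies CCE, then $\nu$ has FC.
\end{proposition}

\begin{proof}
It suffices to verify the hypothesis of Lemma~\ref{compare}(2) for some $\rho$. Let $z\notin D(x)$, and consider the circuit around $x$ in $D(x)$. The point $z$ lies between $A_j$ and $A'_{j+1}$ for some $j$. For $\mu_j$-almost every $y$ we then have $z\in[y,\phi_j(y)]$ and $x\in[\phi_j(y),y]$. The images of these two arcs under $\pi$ are closed sets which cover $X$. They meet only at $\pi(y)$, because the classes are unlinked. Hence $\pi(y)\in[\pi(x),\pi(z)]$. Thus the set $\pi^{-1}([\pi(x),\pi(z)])$ carries a probability measure with logarithmic energy at most $C+\log(C/r)$.

If no $\rho$ works, there are $x_k$ and $z_k\notin D(x_k)$ such that the arcs $[\pi(x_k),\pi(z_k)]$ converge to a point $q$. A weak limit of the corresponding measures is a probability measure on $\pi^{-1}(q)$. It has finite energy by lower semicontinuity. This is impossible, since $\pi^{-1}(q)$ is finite by Theorem~\ref{kiwi}.
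\end{proof}

\subsection{Constructing Gluing Circuits}
In the other direction, we obtain the gluing measures by lifting one measure on an arc of the tree to the two sides of that arc.

\begin{proposition}\label{circuits}
If $\approx_\alpha$ admits a H\"older continuous conformal welding and $\nu$ has FC, then $\alpha$ satisfies CCE.
\end{proposition}

\begin{proof}
The welding embeds $X$ in the plane. We use the Euclidean metric, so that $\pi$ is H\"older with some exponent $\beta>0$. Let $\rho$ be as in FC.

Fix $x\in\T$ and put $q=\pi(x)$. Let $x_1,\dots,x_n$ be the points of $\pi^{-1}(q)$ in counterclockwise order. Choose $z_j$ in the open arc $(x_j,x_{j+1})$, which is $\T\setminus\{x\}$ if $n=1$. The nondegenerate arc $\gamma_j=[q,\pi(z_j)]$ lies in both $\pi([x_j,z_j])$ and $\pi([z_j,x_{j+1}])$. For $w\in\gamma_j$, let $s_j(w)$ be the first point of $[x_j,z_j]$ with image $w$, and let $s_j'(w)$ be the last point of $[z_j,x_{j+1}]$ with image $w$.

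Since $\pi([x_j,s_j(w)])$ contains $[q,w]$, the map $s_j$ is strictly increasing as $w$ moves away from $q$. Likewise $s_j'$ is strictly decreasing. In particular both maps are Borel. As $w\to q$, we have $s_j(w)\to x_j$ and $s_j'(w)\to x_{j+1}$, because these are the only preimages of $q$ in the two arcs.

Choose a nondegenerate closed subarc $\eta_j\subseteq\gamma_j$ which avoids both endpoints of $\gamma_j$. Let $A_j\subseteq(x_j,z_j)$ and $A_{j+1}'\subseteq(z_j,x_{j+1})$ be the smallest closed arcs containing $s_j(\eta_j)$ and $s_j'(\eta_j)$. These arcs are disjoint and in the required order, and $x_j$ lies between $A_j'$ and $A_j$. If $w_j$ is the endpoint of $\eta_j$ farther from $q$ along $\gamma_j$, then $H_j$ ends at $s_j(w_j)$ and $H_{j+1}$ begins at $s_j'(w_j)$. So $D=\bigcup_jH_j$ is a gluing link. Taking all $\eta_j$ close to $q$, we get $\diam\pi(D)<\rho$.

The arc $\eta_j$ has positive one-dimensional Hausdorff measure. By Frostman's lemma it carries a probability measure $m_j$ with $m_j(S)\leq C_1\diam S$ for all Borel sets $S$. Let $\mu_j$ and $\mu'_{j+1}$ be its images under $s_j$ and $s'_j$. For every arc $I\subseteq\T$,
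\[
\max\{\mu_j(I),\mu_{j+1}'(I)\}\leq m_j(\pi(I))\leq C_2|I|^\beta .
\]
So both measures have finite logarithmic energy. The bijection $\phi_j=s_j'\circ\pi$ from $s_j(\eta_j)$ to $s_j'(\eta_j)$ preserves measure and satisfies $y\approx_\alpha\phi_j(y)$.

We have built a nice gluing circuit in $D$, with constants depending on $x$. It is around every point of a neighborhood of $x$. Finitely many such neighborhoods cover $\T$, and finitely many circuits admit common constants $(N,C,r)$. To each $y\in\T$ we assign one of these links whose circuit is around $y$. This gives part (1) of Definition~\ref{ccedef}. Part (2) follows from FC and Lemma~\ref{compare}(1).
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{main_sec}

\subsection{Weldings and Polynomials}
We again assume that $\alpha$ has aperiodic kneading and that $\nu=\nu(\alpha)$. The first lemma is the usual removability argument; compare \cite{Lin,H}.

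\begin{lemma}\label{poly}
Let $\varphi$ be a H\"older continuous conformal welding of $\approx_\alpha$, and let $c=\varphi(\alpha)$. Then $c$ is a CE parameter, $\varphi=\varphi_c$, and $\approx_\alpha$ has no other conformal welding.
\end{lemma}

\begin{proof}
The set $J=\varphi(\T)$ is homeomorphic to $X$. A dendrite does not separate the plane, so $\varphi$ maps $\{|z|>1\}$ onto $\C\setminus J$. Since $h$ respects $\approx_\alpha$, the formula $p(\varphi(z))=\varphi(z^d)$, $|z|\geq1$, defines a continuous map $p:\C\to\C$. Off $J$ it is holomorphic and $d$-to-one, so $p'$ is square integrable on bounded subsets of $\C\setminus J$. By Theorem~\ref{js}, $p$ is entire. Hence it is a monic polynomial of degree $d$.

Since $f^{-1}(v)=\{o\}$, the point $c$ has a single preimage $a$, and $p(z)=(z-a)^d+c$. Comparing the coefficients of $z^{d-1}$ in $p(\varphi(z))=\varphi(z^d)$ gives $a=0$. Thus $p=p_c$, $J=J_c$ and $\varphi=\varphi_c$. By Theorem~\ref{ce}, $c$ is CE.

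If $\tilde\varphi$ is another welding, then $\tilde\varphi\circ\varphi^{-1}$ extends continuously to $\C$ and is univalent off $J$. It is entire by Theorem~\ref{js}, and it is the identity by the normalization.
\end{proof}

\begin{proposition}\label{landing}
If $\nu$ has FC, then every limit point $c$ of the parameter ray of angle $\alpha$ is a CE parameter.
\end{proposition}

\begin{proof}
Write $p=p_c$. By Theorem~\ref{kiwi} all cycles in $\C$ are repelling. So $\C\setminus J_c$ is the basin of infinity and $c\in J_c$. Let $G$ be the closure in $\C\times\T$ of
\[
\{(\varphi_c(te^{2\pi ix}),x):t>1,\ x\in\T\}.
\]
Then $(z,x)\in G$ exactly when $z$ lies on the external ray of angle $x$ or in the impression of $x$. Every $z\in\C$ occurs in such a pair, and by Theorem~\ref{kiwi} the point $\Pi(z):=\pi(x)$ depends only on $z$. The map $\Pi:\C\to X$ has closed graph and compact target, so it is continuous. Since $G$ is invariant under $(z,x)\mapsto(p(z),h(x))$, we have $\Pi\circ p=f\circ\Pi$. The set $G$ is also invariant under $(z,x)\mapsto(e^{2\pi i/d}z,x+1/d)$. Hence $\Pi(0)$ lies in every $X_e$. So $\Pi(0)=o$ and $\Pi(c)=v$.

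Let $\rho$ be as in FC, and choose $r$ with $\diam\Pi(B(z,r))<\rho$ for all $z\in J_c$. Suppose that $z\in J_c$ and
\[
c\in W:=\Comp_{p^i(z)}p^{-(n-i)}(B(p^n(z),r)).
\]
The connected set $\Pi(W)$ contains $[v,f^i(\Pi(z))]$, and its image under $f^{n-i}$ has diameter less than $\rho$. So the number of such $i\in[1,n]$ is at most $N_\rho(\Pi(z),n)$. Thus FC gives condition (4) of Theorem~\ref{ce}.
\end{proof}

\subsection{Proving Theorem~\ref{main} and Corollary~\ref{real}}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that a limit point $c$ of the parameter ray is CE. By Theorem~\ref{ce}, $\varphi_c$ is H\"older continuous up to $\T$, so all impressions are points. By Theorem~\ref{kiwi}, $\varphi_c$ is a welding of $\approx_\alpha$. In particular (c) implies (b).

Proposition~\ref{transfer} gives $\text{(d)}\Rightarrow\text{(e)}\Rightarrow\text{FC}$. Under FC, every limit point $c$ of the ray is CE by Proposition~\ref{landing}, so $\varphi_c$ is a H\"older welding. The welding is unique by Lemma~\ref{poly}, and it determines $p_c$. So there is only one limit point, and (c) holds.

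Assume (b). By Lemma~\ref{poly}, the welding induces a conjugacy $\psi:X\to J_c$ between $f$ and $p_c$, where $c=\psi(v)$ is CE. Proposition~\ref{nec} with $Z=X$ gives (d).

Thus (b), (c), (d), (e) and FC are equivalent. They imply (a) by Proposition~\ref{circuits}, and (a) implies FC by Proposition~\ref{ccefc}. The last assertion follows from the first paragraph and Lemma~\ref{poly}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{real}]
We use two known facts. First, an $S$-unimodal map with only repelling cycles has no nondegenerate interval on which all iterates are monotone, and it is topologically conjugate to a real polynomial $p=z^2+c$ on its interval $I$ of bounded real orbits \cite[Chapter~II]{MS}. Second, an $S$-unimodal map is Collet--Eckmann if and only if it satisfies condition (4) of Theorem~\ref{ce}, with points, balls and components taken in the interval; in particular the property is a topological invariant \cite{NP}. So it suffices to treat $p$ on $I$.

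Define itineraries by the two closed halves of $I$. By the first fact, distinct points have no common itinerary. The kneading sequence $\nu$ is therefore not periodic, since otherwise $c$, and hence $0$, would be periodic. As in Lemma~\ref{proj}, itineraries define a continuous map $\iota:I\to X$ with $\iota\circ p=f\circ\iota$ and $\iota(c)=v$. A point with itinerary $ue\nu$ is sent to $c$ by $p^{|u|+1}$, so it has both itineraries $u0\nu$ and $u1\nu$. Hence $\iota$ is injective.

If $p$ is Collet--Eckmann, then $I\subseteq J_c$, and Proposition~\ref{nec} with $Z=\iota(I)$ and $\psi=\iota^{-1}$ gives KCE. Conversely, KCE implies FC by Proposition~\ref{transfer}. The second paragraph of the proof of Proposition~\ref{landing}, with $\iota$ in place of $\Pi$, then gives the interval version of condition (4).
\end{proof}

\section{Proof of Theorem~\ref{size}}\label{size_sec}

\subsection{From Kneading Sequences to Angles}
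Let $\alpha\in(0,1)$ be irrational, with digits $a_1a_2\ldots$ in base $d$, and regard its iterates as points of $(0,1)$. From $h^{k-1}(\alpha)=(a_k+h^k(\alpha))/d$ we get
\begin{equation}\label{digits}
\nu_k(\alpha)=\begin{cases}a_k,&\text{if }h^k(\alpha)>\alpha,\\
a_k-1\pmod d,&\text{if }h^k(\alpha)<\alpha.\end{cases}
\end{equation}
Call a $d$-adic interval $U$ \textit{$L$-separated} if $h^k(U)\cap U=\emptyset$ for $1\leq k\leq L$. For each $L$, the countably many $L$-separated intervals cover all irrational angles.

\begin{lemma}\label{fiber}
Let $U$ be an $L$-separated interval of length $d^{-l}$, and let $w$ be a word of length $n$. The irrational $\alpha\in U$ for which $\nu(\alpha)$ begins with $w$ are covered by at most $d^l2^{n/L}$ intervals of length $d^{-n}$.
\end{lemma}

\begin{proof}
There are $d^l$ choices for $a_{n+1},\dots,a_{n+l}$. We then recover $a_n,\dots,a_1$ in turn from \eqref{digits}. The digits $a_{k+1},\dots,a_{k+l}$ determine the $d$-adic interval of length $d^{-l}$ containing $h^k(\alpha)$. If it is not $U$, we know on which side of $\alpha$ the point $h^k(\alpha)$ lies, so $a_k$ is determined. If it is $U$, there are two possibilities. The latter happens for at most $n/L$ values $k\in[1,n]$.
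\end{proof}

\subsection{The Upper Bound}
As in \cite{Sm}, we show that an exceptional kneading sequence consists largely of copies of its own beginning. For any $\nu\in\A^\infty$, periodic or not, put
\[
C_K(\nu)=\bigcup_{j\geq1:\,R(j)>K}[j,j+R(j)).
\]

\begin{lemma}\label{copies}
If $\alpha\in\Bad\cup\Per$ is irrational, then for every $K$ the positive integers outside $C_K(\nu(\alpha))$ have lower density zero.
\end{lemma}

\begin{proof}
If $\nu=\nu(\alpha)$ has period $q$, then $R(q)=\infty$ and the claim is clear. Otherwise start at any $j$ and follow the edges $i\to i+R(i)$ until $R(i)\leq K$, if that ever happens. This shows that $[j,j+E_K(j))\subseteq C_K(\nu)$. So positive lower density would give condition (e) with $M=0$.
\end{proof}

\begin{proposition}\label{upper}
The set $\Bad\cup\Per$ has Hausdorff dimension zero.
\end{proposition}

\begin{proof}
Let $W_n(K)$ be the set of prefixes of length $n$ of sequences $\nu$ for which at most $n/K$ integers of $[1,n]$ lie outside $C_K(\nu)$. Given such a $\nu$, intersect the intervals which define $C_K(\nu)$ with $\{1,\dots,n\}$, and choose a minimal subfamily with the same union. No integer lies in three of its members, and each member not containing $n$ has more than $K$ elements. So there are at most $2n/K+2$ members. None contains another, so the family is determined by its sets of left and right endpoints.

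If $j<m<j+R(j)$, then $\nu_m=\nu_{m-j}$. Hence $\nu_1\ldots\nu_n$ is determined by the family, the letters at its left endpoints, and the letters at the uncovered places. Therefore
\[
\#W_n(K)\leq\Bigg(\sum_{s\leq2n/K+2}\binom ns\Bigg)^2d^{3n/K+2}.
\]
Given $\varepsilon>0$, fix $K$ so that this is at most $d^{\varepsilon n}$ for all large $n$, and fix $L\geq1/\varepsilon$. Let $U$ be $L$-separated of length $d^{-l}$. By Lemma~\ref{copies}, for each irrational $\alpha\in(\Bad\cup\Per)\cap U$, the sequence $\nu(\alpha)$ has a prefix in $W_n(K)$ for infinitely many $n$. By Lemma~\ref{fiber}, the $3\varepsilon$-dimensional Hausdorff measure of this set of angles is at most
\[
\lim_{m\to\infty}\sum_{n\geq m}d^{\varepsilon n}\cdot d^l2^{n/L}\cdot d^{-3\varepsilon n}=0.
\]
There are countably many intervals $U$ and countably many rational angles, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{The Lower Bound}
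We use angles which are extremely well approximated by periodic ones. The construction is modelled on the one for Liouville numbers; compare \cite{OR}.

\begin{lemma}\label{liouville}
If $\alpha\notin\Bad\cup\Per$, there is $Q$ such that $\dist(h^n(\alpha),\alpha)\geq e^{-Qn}$ for all $n\geq1$.
\end{lemma}

\begin{proof}
Let $c$ be given by Theorem~\ref{main}, and let $\beta$ be a H\"older exponent of $\varphi_c$. Then
\[
|p_c^n(0)|^d=|p_c^n(c)-c|=|\varphi_c(h^n(\alpha))-\varphi_c(\alpha)|\leq C\dist(h^n(\alpha),\alpha)^\beta .
\]
By \eqref{sum}, the left side decays at most exponentially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{size}]
The first assertion is Proposition~\ref{upper}. If the lower limit is positive, then $\omega(r)\leq r^s$ for some $s>0$ and all small $r$, so $\mathcal H^\omega(\Bad)=0$. Assume now that the lower limit is zero.

We construct nested finite families $\mathcal I_k$ of disjoint closed arcs of length $r_k$, and put $m_k=1/\#\mathcal I_k$. Let $\mathcal I_0$ consist of one closed subarc of $I$. Given $\mathcal I_{k-1}$, there are arbitrarily small $r_k$ with $\omega(r_k)\geq r_k^{1/(4k)}$. Define the integer $n_k$ and the number $s_k$ by
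\[
d^{-n_k}\leq r_k^{1/(2k)}<d^{1-n_k},\qquad s_k=\frac1{d^{n_k}-1}.
\]
If $r_k$ is small, then $n_k\geq2k$ and $r_k<s_k$. Moreover, in each arc of $\mathcal I_{k-1}$ we can then choose $\lceil r_{k-1}/(2s_k)\rceil$ arcs of length $r_k$ centered at distinct multiples of $s_k$. These arcs form $\mathcal I_k$. We have
\begin{equation}\label{mass}
m_k\leq2s_k\frac{m_{k-1}}{r_{k-1}},\qquad s_k\leq2d^{-n_k}\leq2r_k^{1/(2k)}.
\end{equation}
Taking $r_k$ small enough, we may therefore also require that
\[
m_k\leq\omega(r_k)/k,\qquad m_k\leq d^{-n_k/2}.
\]

Let $S$ be the resulting Cantor set, and let $\mu$ be the probability measure on $S$ giving mass $m_k$ to each arc of $\mathcal I_k$. The multiples of $s_k$ are fixed by $h^{n_k}$, so every $\alpha\in S$ satisfies
\[
\dist(h^{n_k}(\alpha),\alpha)\leq d^{n_k}r_k\leq d^{-(k-1)n_k}.
\]
By Lemma~\ref{liouville}, $S\subseteq\Bad\cup\Per$.

An arc $A$ of length $r$ meets at most $r/s_k+2$ arcs of $\mathcal I_k$. If $r_k\leq r<r_{k-1}$ and $k\geq2$, then \eqref{mass} and the two monotonicity properties of $\omega$ give
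\begin{equation}\label{frost}
\mu(A)\leq2r\frac{m_{k-1}}{r_{k-1}}+2m_k
\leq\frac{2r}{k-1}\cdot\frac{\omega(r_{k-1})}{r_{k-1}}+\frac{2\omega(r_k)}k\leq\frac{4\omega(r)}{k-1}.
\end{equation}

We claim that $\mu(\Per)=0$. The measure has no atoms, so rational angles can be ignored. An arc of length $d^{-n_k}$ has mass at most $3m_k\leq3d^{-n_k/2}$. By Lemma~\ref{fiber}, the irrational angles with a given kneading sequence in a $4$-separated interval of length $d^{-l}$ have mass at most $3d^l2^{n_k/4}d^{-n_k/2}$, which tends to zero. There are countably many such intervals and countably many periodic sequences, and the claim follows.

So $\mu$ is carried by $\Bad\cap I$. By \eqref{frost} and the mass distribution principle, $\mathcal H^\omega(\Bad\cap I)\geq(k-1)/4$ for every $k$.

Finally, take the gauge $\omega(r)=(2+\log(1/r))^{-2}$. Since $\int_0^1\omega(r)\,dr/r<\infty$, estimate \eqref{frost} shows that the corresponding measure $\mu$ has finite logarithmic energy. Hence $\Bad\cap I$ has positive capacity.
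\end{proof}

\section{Examples}\label{ex_sec}
In this section $d=2$.

\subsection{Escape Times and Strong Recurrence}
Smirnov's strong recurrence condition (see \cite[Section~4.1]{H}) holds in particular if, for all $D$ and $\tau<1$, some prefix of $\nu(\alpha)$ has more than a proportion $\tau$ of its letters covered by non-initial copies of prefixes longer than $D$.

\begin{proposition}
\begin{enumerate}
\item There is a strongly recurrent angle which satisfies the conditions of Theorem~\ref{main}.
\item There is an angle in $\Bad$ whose kneading sequence satisfies $\sum_{j\leq n}R(j)\leq6n$ for all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $u=00$ for (1) and $u=0$ for (2). Define
\[
w_0=0110,\qquad w_{k+1}=w_k\,u\,(w_k1)^{k+1}\,0^{t_k}.
\]
Here $L_k=|w_ku(w_k1)^{k+1}|$, and $t_k\in\{L_k,L_k+1\}$ is chosen so that $w_{k+1}$ has an even number of zeros. Put $\ell_k=|w_k|$ and $\nu=\lim w_k$. This sequence has infinitely many ones and arbitrarily long runs of zeros, so it is not eventually periodic.

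Each $w_k$ begins and ends with $0$, so every occurrence of $011$ in $w_{k+1}$ lies inside one of the displayed copies of $w_k$. By induction, each non-initial occurrence of $011$ in $w_k$ begins a block $w_i1$ contained in $w_k$, with $i<k$. Since $\nu$ begins with $w_i0$, every $R(j)$ is either at most $3$ or equal to some $\ell_i+1$. In all cases $\nu_1\ldots\nu_{R(j)}$ has an odd number of zeros.

We first realize $\nu$ by an angle. Let $\alpha$ have binary digits $a_1=0$ and $a_{k+1}\equiv a_k+\nu_k+1\pmod2$. Then $\alpha<1/2$ is irrational, and $a_{k+1}$ is the parity of the number of zeros in $\nu_1\ldots\nu_k$. For $j\geq1$, the number $\min\{h^j(\alpha),1-h^j(\alpha)\}$ arises in the same way from $\sigma^j\nu$. It first differs from $\alpha$ in digit $R(j)+1$, where $\alpha$ has a one, so it is less than $\alpha$. Hence $h^j(\alpha)<\alpha$ exactly when $a_{j+1}=0$. By \eqref{digits}, $\nu(\alpha)=\nu$.

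Let $S_k$ be the sum of $R(j)$ over $1\leq j<\ell_k$ with $R(j)>3$. Then $S_0=0$ and
\[
S_{k+1}=S_k+(k+1)(S_k+\ell_k+1).
\]
As $\ell_{k+1}\geq2L_k$, induction gives $S_k\leq\ell_k$. Let $\ell_k\leq n<\ell_{k+1}$. At most $n/(\ell_k+1)$ of the displayed blocks $w_k1$ begin at a shift $j\leq n$, and each contributes at most $2\ell_k+1$. So the sum of $R(j)$ over $j\leq n$ with $R(j)>3$ is at most $3n$; for $n<\ell_0$ it is zero. Thus $\sum_{j\leq n}R(j)\leq6n$ for both choices of $u$.

If $u=00$, then $R(\ell_k+1)=2$ for all $k$. So $E_3(j)=R(j)$ whenever $R(j)>3$, and KCE holds. The non-initial copies of $w_k$ cover $(k+1)\ell_k$ of the first $L_k$ letters, and $(k+1)\ell_k/L_k\to1$. So $\alpha$ is strongly recurrent.

If $u=0$, put $q=\ell_k+1$. Then $R(iq)=q$ for $1\leq i\leq k+1$, and the edges from $iq$ lead to $q$ and $(i+1)q$. Hence $E_K(q)\geq(k+1)q$ as soon as $q>K$. So KCE fails.
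\end{proof}

\subsection{Generalized Cylinder Sets}
The generalized cylinder set $GCS_n(x)$ of \cite[Section~5.1]{H} is the pull-back $D^{(n)}(x)$ of \eqref{pull}, where $D(y)$ is the closed semicircle $\overline{T_e}$ containing $y$. The conjecture in \cite[Section~6.2]{H} asserts that if $\alpha$ is neither preperiodic nor strongly recurrent, then for each $i\geq1$ we have $h^i(\alpha)\notin GCS_n(\alpha)$ for all large $n$.

\begin{proposition}
This conjecture fails for a set of angles of Hausdorff dimension at least $1/2$.
\end{proposition}

\begin{proof}
Let $S$ be the set of irrational angles whose binary expansion is a concatenation of the blocks $01$ and $10$. It has dimension $1/2$, lies in $(1/3,2/3)$, and satisfies $h^2(S)\subseteq S$. Let $\alpha\in S$. Then $S\subseteq T_0$.

We claim that $S\subseteq GCS_n(x)$ for all even $n$ and all $x=h^{2k}(\alpha)$, $k\geq0$. This is clear for $n=0$. If it holds for $n$, then $GCS_n(h^2(x))$ contains $S$, and so contains $\alpha$. By \eqref{pull}, $GCS_{n+1}(h(x))\supseteq h^{-1}(S)$, and then $GCS_{n+2}(x)\supseteq h^{-2}(S)\cap T_0\supseteq S$.

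Thus $h^2(\alpha)\in GCS_n(\alpha)$ for every even $n$. The strongly recurrent angles have dimension zero (\cite{Sm}, \cite[Section~4.1]{H}), so removing them from $S$ leaves a set of dimension $1/2$.
\end{proof}

\end{document}
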